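\documentclass[12pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent{\textbf {#1}  }}  {\hfill$\Box$\bigskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Graphs with many $r$-cliques contain all degenerate $r$-partite graphs of linear order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $cn^{r}$ cliques of order $r$ force an $n$-vertex graph to contain
all $d$-degenerate $r$-colorable graphs with at most $2^{-24d/c}n$ vertices, and we
prove the analog for hypergraphs. The exponents have the right order in $d$. The
method also shows that a $d$-degenerate graph with $m$ vertices has Ramsey number at
most $2^{O(d^{3/2}\log^{3}d)}m$. The constant in Lee's solution of the
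Burr--Erd\H{o}s conjecture is doubly exponential in $d$.\medskip
\end{abstract}

\subsection*{Main results}

Which subgraphs are forced by a positive density of cliques?

Nikiforov \cite{Nik08} proved that $cn^{r}$ cliques of order $r$ in a graph with $n$
vertices force a complete $r$-partite graph $K_{r}(s,\ldots,s,t)$ with
$s=\lfloor c^{r}\ln n\rfloor$ and $t>n^{1-c^{r-1}}$, provided $s\geq1$. This yields the
logarithmic bound of Bollob\'{a}s and Erd\H{o}s \cite{BoEr73} in the Erd\H{o}s--Stone
theorem. Later work improved the dependence on $c$ (see \cite{FWZ26,GHW25}), and Mubayi
\cite{Mub26} extended the result to hypergraphs.

A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most
$d$ earlier neighbors. Nikiforov's subgraph is $(r-1)s$-degenerate, and its order is $n$
divided by an exponential in $s$. One may ask whether degeneracy and chromatic number are
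all that matters.

This is a density form of a problem of Burr and Erd\H{o}s \cite{BuEr75}, who conjectured
that a $d$-degenerate graph with $m$ vertices has Ramsey number at most $C(d)m$. After
almost linear bounds by Kostochka and Sudakov \cite{KoSu03} and others, Lee \cite{Lee17}
proved the conjecture. For chromatic number $r$ and large $m$ his constant is
$2^{d2^{O(r)}}$, and $r$ can be as large as $d+1$. The true constant is conjectured to be
$2^{O(d)}$ (see \cite{CFS15}). Dragani\'{c} and Sudakov \cite{DrSu26} recently reached this
bound for graphs of maximum degree $d$.

In this note we answer the density question, and we reduce the Burr--Erd\H{o}s constant to
$2^{d^{3/2+o(1)}}$. Our proofs do not use Lee's theorem.

Logarithms are binary, and a \emph{$k$-graph} is a $k$-uniform hypergraph. An
\emph{$r$-clique} in a $k$-graph is a set of $r\geq k$ vertices all of whose $k$-subsets are
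edges. The \emph{skeleton} of a $k$-graph joins two vertices if they lie in a common edge. We
call a $k$-graph $d$-degenerate or $r$-colorable if its skeleton is. We write $R(H;q)$ for the
least $n$ such that every $q$-coloring of the complete $k$-graph $K_{n}^{(k)}$ contains a
monochromatic $H$, and we let $R(H)=R(H;2)$.

\begin{theorem}
\label{thD}Let $r\geq k\geq2$, $d\geq1$ and $c>0$. A $k$-graph with $n$ vertices and at least
$cn^{r}$ $r$-cliques contains every $d$-degenerate $r$-colorable $k$-graph with at most
$2^{-6(4d)^{k-1}/c}n$ vertices. For graphs this number is $2^{-24d/c}n$.
\end{theorem}

\begin{theorem}
\label{thQ}Let $r\geq k\geq2$, $d\geq1$, $q\geq2$, and let $H$ be a $d$-degenerate
$r$-colorable $k$-graph with $m$ vertices. Then
\[
R(H;q)\leq\max\bigl\{q,R(K_{8rd}^{(k)};q)\bigr\}^{15}m.
\]
In particular, if $H$ is a graph, then $R(H;q)\leq q^{120qrd}m$.
\end{theorem}

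\begin{theorem}
\label{thR}If $d$ is sufficiently large, every $d$-degenerate graph $H$ with $m$ vertices and
chromatic number $r$ satisfies
\[
R(H)\leq2^{d\sqrt{r}\log^{3}d}\,m.
\]
Consequently, $R(H)\leq2^{O(d^{3/2}\log^{3}d)}m$ for all $d\geq2$ and all $d$-degenerate graphs $H$.
\end{theorem}

\subsubsection*{Remarks}

\begin{itemize}
\item[-] The exponent $d^{k-1}$ in Theorem \ref{thD} cannot be lowered. For large $n$, a random
$k$-graph of density $1/2$ has a positive density of $r$-cliques. It has no complete $k$-partite
subgraph with $k-1$ parts of size $d$ and one part larger than $2^{1-d^{k-1}}n$. Likewise
$R(K_{2}(d,m))\geq2^{d-1}m$ for large $m$, so for fixed $q$ and $r$ the graph case of Theorem
\ref{thQ} has the right exponent.

\item[-] Taking $H$ complete $r$-partite in Theorem \ref{thD} gives the theorems of Nikiforov and
Mubayi, up to the constants. By supersaturation, it also gives an Erd\H{o}s--Stone theorem for
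subgraphs of linear order: if the edge density exceeds $1-1/(r-1)$ by a constant, then all
$d$-degenerate $r$-colorable graphs with $2^{-O(d)}n$ vertices are present.

\item[-] For bipartite graphs a density theorem is in \cite{Lee17}. Fox, Sankar, Simkin, Tidor and
Zhou \cite{FSSTZ} introduced the degeneracy of the skeleton, studied the corresponding Tur\'{a}n
problem for $k$-partite $k$-graphs, and proved that the Ramsey numbers in Theorem \ref{thQ} are
linear in $m$. By the first remark, a general density theorem applied to the $r$-graph of cliques
cannot give an exponent below $d^{r-1}$. For graphs of maximum degree $d$, a bound of the form
$q^{O(qrd)}m$ is due to Fox and Sudakov \cite{FoSu09}.

\item[-] The idea of letting the vertices of a fixed clique stand in for vertices not yet embedded
comes from \cite{DrSu26}. Controlling a random greedy embedding by negative moments of its candidate
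sets is Lee's idea \cite{Lee17}. Lemma \ref{leS}(i) rests on a counting argument of Mubayi
\cite{Mub26}, and Lemma \ref{leG} is a version of a lemma of Graham, R\"{o}dl and Ruci\'{n}ski
\cite{GRR00}. We include proofs of both.\bigskip
\end{itemize}

All three theorems use the following structure. Let $G$ be a $k$-graph with vertex set $V$, where
$|V|=n$. A \emph{frame} is a sequence $W=(W_{1},\ldots,W_{r})$ of \emph{blocks} $W_{i}\in V^{s}$ such
that any $k$ entries from $k$ different blocks form an edge. An \emph{$(r,s,\eps)$-system} is a nonempty
set $\mathcal{W}$ of frames with this property: for every $W\in\mathcal{W}$ and every $i$, at least
$(\eps n)^{s}$ members of $\mathcal{W}$ agree with $W$ outside the $i$th block.

\begin{lemma}
\label{leS}Let $r\geq k\geq2$ and $s\geq2$.

(i) A $k$-graph with $n$ vertices and at least $cn^{r}$ $r$-cliques has an
$(r,s,2^{-s^{k-1}/c})$-system.

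(ii) If $n\geq R\geq\max\{q,R(K_{2rs}^{(k)};q)\}$, then in every $q$-coloring of $K_{n}^{(k)}$ some color
has an $(r,s,R^{-3})$-system.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be a nonempty set of frames which, for each $i$, take at most $P$ values outside the
$i$th block. As long as possible, remove a nonempty class of fewer than $(\eps n)^{s}$ frames consisting
of all those with a given value outside some block. Fewer than $rP(\eps n)^{s}$ frames are removed. Hence
\begin{equation}
\text{if }|\mathcal{F}|\geq rP(\eps n)^{s},\text{ then }\mathcal{F}\text{ contains an }(r,s,\eps)\text{-system.}
\label{prune}
\end{equation}

(i) Choose $W\in(V^{s})^{r}$ uniformly. Let $J(W)$ be the set of $a\in[s]^{r}$ for which the entries
$W_{1,a_{1}},\ldots,W_{r,a_{r}}$ form an $r$-clique. For $J\subset[s]^{r}$ put
$\pi(J)=\Pr(J\subset J(W))$. Then $\pi_{\ast}=\pi([s]^{r})$ is the proportion of frames.

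Given the other blocks, the conditions on the $s$ entries of $W_{i}$ are independent. H\"{o}lder's
inequality therefore gives $\pi(J)\leq\prod_{b=1}^{s}\pi(J^{b})^{1/s}$, where $J^{b}$ consists of all $a$
that belong to $J$ after $a_{i}$ is replaced by $b$. Applying this for $i=1,\ldots,r$ produces $s^{r}$
sets, of which $|J|$ equal $[s]^{r}$ and the others are empty. Thus $\pi(J)\leq\pi_{\ast}^{|J|/s^{r}}$.

The set $J(W)$ takes at most $Q=2^{\binom{r}{k}s^{k}}$ values, so $\E[1/\pi(J(W))]\leq Q$. By Jensen's
inequality,
\[
\log Q\geq\E\log\frac{1}{\pi(J(W))}\geq\frac{\E|J(W)|}{s^{r}}\log\frac{1}{\pi_{\ast}}
\geq r!\,c\log\frac{1}{\pi_{\ast}}.
\]
Hence $\pi_{\ast}\geq2^{-s^{k}/(2c)}$. Since $c\leq1/r!$, we have $r\leq2^{1/(2c)}$, and so
$\pi_{\ast}\geq r2^{-s^{k}/c}$. Now use (\ref{prune}) with $P=n^{(r-1)s}$.

(ii) Every $R$-set contains a monochromatic $2rs$-clique. By double counting, some color has at least
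$(n/R)^{2rs}/q$ such cliques. Let $\kappa_{j}$ be the number of ordered $js$-cliques of this color. As
$\kappa_{r}\leq n^{rs}$, some $j$ with $r<j\leq2r$ satisfies
\[
\kappa_{j}/\kappa_{j-1}\geq n^{s}R^{-2s}/q\geq j(n/R^{3})^{s}.
\]
View the ordered $js$-cliques as frames with $j$ blocks. By (\ref{prune}) they contain a
$(j,s,R^{-3})$-system. Fix the last $j-r$ blocks to be those of one of its members. The possible first $r$
blocks form the required system.
\end{proof}

Next we describe the embedding. Let $H$ be a $k$-graph with $m$ vertices, and let $\chi:V(H)\to[r]$ be a
proper coloring of its skeleton. Order $V(H)$ so that each vertex has at most $d$ earlier neighbors in the
skeleton, called its \emph{parents}. Suppose that $G$ has an $(r,4d,\eps)$-system $\mathcal{W}$.

Let $W\in\mathcal{W}$ and $v\in V(H)$, and let $y$ assign a vertex $y_{u}\in V$ to each parent $u$ of $v$.
Define $C_{v}(W,y)$ to be the set of $x\in V$ with the following property. Whenever we take an edge
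$e\ni v$ of $H$ and replace $v$ by $x$, each earlier $u\in e$ by $y_{u}$, and each later $u\in e$ by any
entry of $W_{\chi(u)}$, we obtain an edge of $G$. Put
\[
\omega_{v}(W,y)=n/|C_{v}(W,y)|.
\]
Let $I_{v}(W,y)$ be $1$ if all entries of $W_{\chi(v)}$ lie in $C_{v}(W,y)$, and $0$ otherwise. Products with
a factor $I_{v}=0$ are taken to be $0$.

The set $C_{v}(W,y)$ does not depend on the block $W_{\chi(v)}$. If $W$ is uniform in $\mathcal{W}$, then,
given the other blocks, $I_{v}=1$ has probability at most $|C_{v}|^{4d}/(\eps n)^{4d}$. Therefore, for every
fixed $y$,
\begin{equation}
\E_{W}\bigl[I_{v}\,\omega_{v}^{4d}\bigr]\leq\eps^{-4d}. \label{mom}
\end{equation}

Choose $W\in\mathcal{W}$ uniformly. Independently give each vertex of $G$ a \emph{label}, equal to $j$ with
probability $2^{-j-1}$ for $j=0,1,\ldots$ A \emph{rule} repeatedly either stops or names an unembedded vertex
of $H$ whose parents are all embedded. It may depend on everything that has happened so far, and it names at
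most $m_{0}\geq1$ vertices. We build a partial map $\varphi$ as follows.\medskip

\textbf{While} \emph{the rule names a vertex $v$} \textbf{do}

\qquad\emph{Let $y$ be the images of the parents of $v$, and set $X_{v}=\omega_{v}(W,y)$.}

\qquad\emph{Take the unused vertices of $C_{v}(W,y)$ with label $\lfloor\log X_{v}\rfloor$.}

\qquad\emph{If there are fewer than $n/(8X_{v}^{2})$ of them, halt with failure.}

\qquad\emph{Otherwise choose $\varphi(v)$ uniformly among them.}\medskip

Set $X_{v}=0$ if $v$ is never named. Whenever $v$ is named, we have $I_{v}(W,y)=1$, and so
$1\leq X_{v}\leq n$. Indeed, let $e\ni v$ be an edge. If $v$ is the first vertex of $e$, the condition for $e$
holds because $W$ is a frame. Otherwise it follows from $\varphi(u)\in C_{u}$, where $u$ is the vertex
preceding $v$ in $e$. Clearly $\varphi$ is injective and maps every edge inside its domain to an edge of $G$.

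\begin{lemma}
\label{leE}Let $B=3\eps^{-2}$. For every rule the following hold.

(i) If $u_{1},\ldots,u_{l}$ are distinct vertices of $H$, $l\leq d$, and $\mathcal{B}\subset V^{l}$, then the
probability that they are all embedded and $(\varphi(u_{1}),\ldots,\varphi(u_{l}))\in\mathcal{B}$ is at most
$(3B)^{d}(|\mathcal{B}|/n^{l})^{1/2}$.

(ii) If $n\geq32dB^{2}(4m/m_{0})^{1/d}m_{0}$, then failure has probability at most $1/2$.
\end{lemma}

\begin{proof}
Write $\Theta$ for $W$ together with the labels. Let $E$ be the event that $u_{1},\ldots,u_{l}$ are all
embedded, and let $\varphi(\mathbf{u})$ be the sequence of their images. Fix $\Theta$ and $y\in V^{l}$. When
$u_{i}$ is named, it is sent to $y_{i}$ with conditional probability at most $8X_{u_{i}}^{2}/n$. So the product
of the factors $n\mathbf{1}[\varphi(u_{i})=y_{i}]/(8X_{u_{i}}^{2})$, taken over the $u_{i}$ named so far, is a
nonnegative supermartingale. Hence
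\[
\E\Bigl[\mathbf{1}_{E}\,\mathbf{1}[\varphi(\mathbf{u})=y]\prod_{i}(8X_{u_{i}}^{2})^{-1}\Bigm|\Theta\Bigr]\leq n^{-l}.
\]
For a nonnegative function $f(\Theta,y)$ put $\Vert f\Vert^{2}=n^{-l}\sum_{y}\E f(\Theta,y)^{2}$. Multiply the last
inequality by $f^{2}$, sum over $y$, average over $\Theta$, and apply the Cauchy--Schwarz inequality. This gives
\[
\E\bigl[\mathbf{1}_{E}f(\Theta,\varphi(\mathbf{u}))\bigr]\leq\Vert f\Vert\Bigl(\E\prod_{i}8X_{u_{i}}^{2}\Bigr)^{1/2}.
\]
If $\E X_{u_{i}}^{2d}\leq B^{2d}$ for all $i$, then H\"{o}lder's inequality and $l\leq d$ give
\begin{equation}
\E\bigl[\mathbf{1}_{E}f(\Theta,\varphi(\mathbf{u}))\bigr]\leq(3B)^{d}\Vert f\Vert. \label{cs}
\end{equation}

We show by induction along the order that
\begin{equation}
\E X_{v}^{2d}\leq B^{2d}\quad\text{for all }v\in V(H). \label{xv}
\end{equation}
Apply (\ref{cs}) to the parents of $v$, with $f=I_{v}\omega_{v}^{2d}$. By (\ref{mom}),
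$\Vert f\Vert\leq\eps^{-2d}$, so $\E X_{v}^{2d}\leq(3B\eps^{-2})^{d}=B^{2d}$. Thus (\ref{xv}) holds, and (\ref{cs})
holds unconditionally. Taking $f$ to be the indicator of $\mathcal{B}$ proves (i).

Call a named vertex $v$ \emph{starved} if fewer than $n/(4X_{v}^{2})$ vertices of its set $C_{v}$, used or not, have
label $\lfloor\log X_{v}\rfloor$. For fixed $W$ and $y$ with $I_{v}=1$, the number of vertices of $C_{v}(W,y)$ with
label $\lfloor\log\omega_{v}\rfloor$ is binomial with mean at least $n/(2\omega_{v}^{2})$. By Chernoff's bound, it is
less than $n/(4\omega_{v}^{2})$ with probability at most
\[
\exp\bigl(-n/(16\omega_{v}^{2})\bigr)\leq(32d\omega_{v}^{2}/n)^{2d}.
\]
Let $f$ be $I_{v}$ times the indicator of this event. Then (\ref{mom}) gives $\Vert f\Vert\leq(32d\eps^{-2}/n)^{d}$. By
(\ref{cs}) and the hypothesis of (ii), $v$ is starved with probability at most $(32dB^{2}/n)^{d}\leq1/(4m)$.

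Together with (\ref{xv}) and Markov's inequality, this shows that with probability at least $1/2$ no vertex is starved
and $\sum_{v}X_{v}^{2d}\leq4mB^{2d}$. Suppose that both hold. Let $v$ be named, and put $j=\lfloor\log X_{v}\rfloor$.
Every used vertex with label $j$ is the image of some $u$ with $X_{u}\geq2^{j}$. The number of such $u$ is at most
\[
\min\bigl\{m_{0},\,4m(B/2^{j})^{2d}\bigr\}\leq m_{0}^{1-1/d}(4m)^{1/d}B^{2}4^{-j}
\leq\frac{n}{32\cdot4^{j}}\leq\frac{n}{8X_{v}^{2}}.
\]
As $v$ is not starved, at least $n/(8X_{v}^{2})$ choices remain, so there is no failure.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thD} and \ref{thQ}}]
Use the rule that names all vertices in order, with $m_{0}=m$. By Lemma \ref{leE}(ii), a $k$-graph with an
$(r,4d,\eps)$-system contains $H$ whenever
\begin{equation}
n\geq1152\,d\,\eps^{-4}m. \label{size}
\end{equation}

For Theorem \ref{thD}, put $x=(4d)^{k-1}/c$. Lemma \ref{leS}(i) gives a system with $\eps=2^{-x}$. Since $x\geq8d$, we have
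$1152d\leq2^{2x}$, so $n\geq2^{6x}m$ implies (\ref{size}).

For Theorem \ref{thQ}, let $R$ be the maximum in its statement. Lemma \ref{leS}(ii) gives a monochromatic system with
$\eps=R^{-3}$. Since $R\geq16d$, the choice $n=R^{15}m$ satisfies (\ref{size}). For graphs, use the classical bound
$R(K_{M};q)\leq q^{qM}$.
\end{proof}

For Theorem \ref{thR} we use a system only for the vertices of very large degree and a few exceptional ones. The other
vertices go into sets of the following kind. Given a graph and $\rho,\sigma\in(0,1)$, call a nonempty vertex set $Y$
\emph{$(\rho,\sigma)$-rich} if, for every $X\subset Y$ with $|X|\geq\sigma|Y|$, fewer than $\sigma|Y|$ vertices of $Y$ have
fewer than $\rho|X|$ neighbors in $X$. The \emph{density} of a probability measure $\mu$ on the vertices is the probability
that two independent $\mu$-random vertices are adjacent.

\begin{lemma}
\label{leG}Let $U$ be a nonempty vertex set, $h\geq0$ an integer, and $N=(\sigma/2)^{h}|U|$. Either $U$ contains a
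$(\rho,\sigma)$-rich set of size at least $N$, or $U$ carries a probability measure with all atoms at most $1/N$ and density
at most $2^{-h}+2\rho$.
\end{lemma}

\begin{proof}
We use induction on $h$. For $h=0$ take the uniform measure. Let $h>0$, and suppose that $U$ has no rich subset of size at
least $N$. Then there are $X,U'\subset U$, both of size at least $\sigma|U|$, such that each vertex of $U'$ has fewer than
$\rho|X|$ neighbors in $X$. The induction hypothesis gives a measure $\mu_{1}$ on $U'$. At least half of the vertices of $X$
have a neighborhood of $\mu_{1}$-measure at most $2\rho$. The induction hypothesis gives a measure $\mu_{2}$ on these vertices.
The measure $(\mu_{1}+\mu_{2})/2$ has atoms at most $1/N$ and density at most
$\frac{1}{2}(2^{1-h}+2\rho)+\rho=2^{-h}+2\rho$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thR}}]
We may assume $2\leq r\leq d+1$. Asymptotic notation refers to $d\to\infty$ and is uniform in $r$ and $m$. Put
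\[
\ell=\log d,\qquad A=\lfloor d\sqrt{r}\,\ell^{3}\rfloor,\qquad n=2^{A}m,
\]
and color the edges of $K_{n}$ red and blue. By Theorem \ref{thQ}, we may assume $A<8000rd$. Set
\[
D=8d,\qquad h=\lceil3\ell\rceil,\qquad\rho=2^{-h},\qquad t=\lfloor d\sqrt{r}\,\ell^{-1/2}\rfloor,
\]
\[
z_{0}=A,\qquad b_{i}=\lfloor z_{i}/(1000h)\rfloor,\qquad z_{i+1}=z_{i}+b_{i},\qquad
\sigma_{i}=2^{-6b_{i}},\qquad\beta=2^{-b_{0}}.
\]
Let $J$ be the least index with $z_{J}\geq8000rd$, and put $T=z_{J}$. Then $T=O(rd)$ and $J=O(\ell^{2})$, so
\begin{equation}
Jth=o(A),\qquad Dh=o(b_{0}),\qquad tb_{0}=\Theta(rd^{2}\ell^{3/2}). \label{par}
\end{equation}

\emph{Step 1: ordering $H$.} Let $L_{0}=V(H)$. Let $L_{g+1}$ be the set of $v\in L_{g}$ which, for some $f\leq g$, have more than
$8^{g+1-f}d$ neighbors in $L_{f}$. Since $L_{f}$ spans at most $d|L_{f}|$ edges, induction gives $|L_{g}|\leq2^{-g}m$; indeed,
\[
|L_{g+1}|\leq\sum_{f\leq g}2\cdot8^{f-g-1}2^{-f}m\leq2^{-g-1}m.
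\]
Fix a proper $r$-coloring of $H$. List the layers $L_{g}\setminus L_{g+1}$ by decreasing $g$, and list each layer one color class
after another. Then every vertex has at most $D$ parents.

Put $S_{i}=L_{z_{i}-A}$, so that $S_{0}=V(H)$ and $|S_{i}|\leq2^{-z_{i}}n$. For $i<J$, say that the vertices of
$S_{i}\setminus S_{i+1}$ have \emph{level} $i$. A vertex of level $i$ has at most $8^{b_{i}}d$ neighbors in $S_{i}$ and at most
$8^{T}d$ neighbors altogether.

The \emph{ancestors} of $v$ are the vertices reached from $v$ by repeatedly passing to a parent, including $v$ itself. Such a chain
has at most $r$ vertices in each layer. Hence every vertex has at most $D^{rT}$ ancestors outside $S_{J}$.\medskip

\emph{Step 2: preparing both colors.} We construct sets $V(K_{n})=V_{0}\supset V_{1}\supset\cdots$ with
$|V_{i}|\geq(\rho^{t}/2)^{2i}n$. By (\ref{par}),
\begin{equation}
(\rho^{t}/2)^{2J}n\geq2^{-A/100}n. \label{big}
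\end{equation}
We stop at $V_{j}$ if $2^{z_{j}}>n$, or if the red or the blue graph induced by $V_{j}$ has an $(r,4D,2^{-z_{j}/20})$-system. By Lemma
\ref{leS}(ii) with $R=2^{128rd}$, we stop at some $j\leq J$.

Suppose that we do not stop at $V_{i}$, and put $N=2^{-z_{i}/50}n$. We claim that
\begin{equation}
\text{every probability measure on }V_{i}\text{ with atoms at most }1/N\text{ has red density }>3\rho. \label{nom}
\end{equation}
If $\mu$ is a counterexample, let $Z$ be the set of vertices of $V_{i}$ whose red neighborhood has measure at most $6\rho$. Then
$\mu(Z)\geq1/2$. Any set of at most $4rD$ vertices of $Z$ has a common blue neighborhood in $Z$ of measure at least
\[
1/2-4rD(6\rho+1/N)\geq1/4,
\]
and hence of size at least $N/4$. So the ordered blue cliques with $4rD$ vertices in $Z$ form an $(r,4D,2^{-z_{i}/20})$-system on $V_{i}$, a
contradiction.

Let $U\subset V_{i}$ have at least $2^{-A/100}n$ vertices. At least half of them have at least $\rho|U|$ red neighbors in $U$; otherwise the
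uniform measure on the remaining ones contradicts (\ref{nom}). Apply Lemma \ref{leG} to this half. Since $(\sigma_{i}/2)^{h}|U|/2\geq N$,
statement (\ref{nom}) excludes its second alternative. We obtain a set $Y\subset U$ with $|Y|\geq N$ that is $(\rho,\sigma_{i})$-rich in red,
each of whose vertices has at least $\rho|U|$ red neighbors in $U$.

We now use dependent random choice (see \cite{FoSu11}). Let $U'$ be the common red neighborhood in $U$ of $t$ independent random vertices of $Y$.
Let $F$ count the $D$-tuples from $U'$ with fewer than $\beta|Y|$ common red neighbors in $Y$. Then $\E|U'|\geq\rho^{t}|U|$ by convexity, and
$\E F\leq\beta^{t}n^{D}$. So some outcome satisfies
\[
\frac{|U'|}{\rho^{t}|U|}-\frac{F}{2\beta^{t}n^{D}}\geq\frac{1}{2}.
\]
For this outcome, $|U'|\geq\rho^{t}|U|/2$ and $F\leq2(\beta/\rho)^{t}n^{D}$.

Apply this with $U=V_{i}$. Then apply it to the resulting set $U'$ with the colors exchanged, as (\ref{big}) allows, and call the final set
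$V_{i+1}$.

Let $j$ be the index at which we stop. Both colors were treated alike, so we may assume that the system on $V_{j}$, if there is one, is red. From now
on we consider only red edges. For each $i<j$ we have a $(\rho,\sigma_{i})$-rich set $Y_{i}\subset V_{i}$ with $|Y_{i}|\geq2^{-z_{i}/50}n$. Moreover,
the set $\mathcal{B}_{i}$ of $D$-tuples from $V_{i+1}$ with fewer than $\beta|Y_{i}|$ common neighbors in $Y_{i}$ has size at most
$2(\beta/\rho)^{t}n^{D}$.

Put $\eta=2^{-5T}$. Call a sequence of $l\leq D$ vertices of $V_{i+1}$ \emph{$i$-safe} if it begins fewer than $(\eta n)^{D-l}$ members of
$\mathcal{B}_{i}$. The order of its terms is immaterial. Counting members of $\mathcal{B}_{i}$, and using $|V_{i+1}|\geq\eta n$, gives three facts.

(a) An $i$-safe sequence has at least $\beta|Y_{i}|$ common neighbors in $Y_{i}$.

(b) If $l<D$, fewer than $\eta n$ vertices of $V_{i+1}$ extend a given $i$-safe sequence of length $l$ to one that is not $i$-safe.

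(c) At most $\xi n^{l}$ sequences of length $l$ from $V_{i+1}$ are not $i$-safe, where, by (\ref{par}),
\[
\xi=2(\beta/\rho)^{t}\eta^{-D}=2^{-\Omega(rd^{2}\ell^{3/2})}.
\]
In particular, the empty sequence is $i$-safe.\medskip

\emph{Step 3: the vertices of large degree.} We embed into $V_{j}$ a set $S\supset S_{j}$, closed under taking parents, with
$|S|\leq3\cdot2^{-z_{j}}n$, so that
\begin{equation}
\text{if }v\notin S\text{ has level }i\text{, the images of its parents in }S\text{ form an }i\text{-safe sequence.} \label{safe}
\end{equation}
If $2^{z_{j}}>n$, then $S_{j}$ is empty and we take $S=\varnothing$. Otherwise run the procedure of Lemma \ref{leE} on $V_{j}$, with $D$ in place of $d$,
with $\eps=2^{-z_{j}/20}$, and with $m_{0}=\lceil2^{1-z_{j}}n\rceil\leq3\cdot2^{-z_{j}}n$. The hypothesis of Lemma \ref{leE}(ii) holds, because
\[
32DB^{2}(4m/m_{0})^{1/D}m_{0}\leq864D\cdot2^{z_{j}/5+z_{j}/D-z_{j}}n\leq2^{-z_{j}/2}n\leq|V_{j}|.
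\]

The rule first names the vertices of $S_{j}$ in order. It then repeatedly looks for an unembedded vertex, of level $i$ say, such that the images of its
embedded parents are not $i$-safe. It calls the first such vertex a \emph{trigger} and names its unembedded ancestors in order. The rule stops when there is
no such vertex, or when it has named $m_{0}$ vertices.

A vertex has at most $2^{D}$ sets of parents. By Lemma \ref{leE}(i) and (c), it becomes a trigger with probability at most
\[
2^{D}(3B)^{D}\bigl(\xi\,(n/|V_{j}|)^{D}\bigr)^{1/2}\leq2^{O(rd^{2})}\xi^{1/2}.
\]
Each trigger accounts for at most $D^{rT}=2^{O(rd^{2}\ell)}$ named vertices. So the expected number of named vertices outside $S_{j}$ is at most
\[
2^{O(rd^{2}\ell)}\xi^{1/2}m\leq2^{-z_{j}-2}n.
\]
By Markov's inequality and Lemma \ref{leE}(ii), with probability at least $1/4$ there is no failure and fewer than $2^{-z_{j}}n$ vertices outside $S_{j}$ are
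named. In that event fewer than $m_{0}$ vertices are named altogether, so the rule stopped for lack of a trigger. The embedded set $S$ therefore satisfies
(\ref{safe}).\medskip

\emph{Step 4: the remaining vertices.} We embed the vertices outside $S$ in order, sending those of level $i$ into $Y_{i}$. Let $v$ be such a vertex, of level
$i$. Call a parent of $v$ \emph{outer} if it belongs to $S\cup S_{i+1}$, and \emph{inner} otherwise. Outer parents are mapped into $V_{i+1}$, and they are all
embedded before the inner ones. Let $\Gamma(v)$ be the set of common neighbors in $Y_{i}$ of the images of the embedded parents of $v$. We maintain two
properties for every unembedded $v$:

\begin{itemize}
\item[-] the images of its embedded outer parents form an $i$-safe sequence;

\item[-] $|\Gamma(v)|\geq\beta\rho^{g}|Y_{i}|$, where $g$ is the number of its embedded inner parents.
\end{itemize}

The first property holds initially by (\ref{safe}). While $g=0$, it implies the second by (a). By (\ref{par}), the second property gives
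$|\Gamma(v)|\geq2^{-2b_{i}}|Y_{i}|\geq\sigma_{i}|Y_{i}|$.

Let $u$ be the next vertex, and let $i$ be its level. All its embedded neighbors are parents, so any unused vertex of $\Gamma(u)$ is a legitimate image. Each
unembedded neighbor of level $i$ excludes fewer than $\sigma_{i}|Y_{i}|$ choices, since $Y_{i}$ is rich. Each unembedded neighbor of a lower level excludes fewer
than $\eta n$ choices, by (b). At most $|S|+|S_{i}|\leq4\cdot2^{-z_{i}}n$ vertices are already used. The number of excluded choices is therefore at most
\[
8^{b_{i}}d\sigma_{i}|Y_{i}|+8^{T}d\eta n+4\cdot2^{-z_{i}}n
=d2^{-3b_{i}}|Y_{i}|+d2^{-2T}n+4\cdot2^{-z_{i}}n.
\]
Since $|Y_{i}|\geq2^{-z_{i}/50}n$ and $b_{i}\leq z_{i}/1000\leq T/1000$, this is less than $2^{-2b_{i}}|Y_{i}|\leq|\Gamma(u)|$. So $u$ can be embedded with both
properties preserved, and in the end we obtain a red copy of $H$.

The last assertion of the theorem follows from $r\leq d+1$ for large $d$, and from Theorem \ref{thQ} for bounded $d$.
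\end{proof}

\subsubsection*{Concluding remarks}

The conjectured bound $R(H)\leq2^{O(d)}m$ remains open. We obtain it when the chromatic number is bounded, and up to a polylogarithmic factor in the exponent when
the chromatic number is polylogarithmic in $d$. The factor $\sqrt{r}$ in Theorem \ref{thR} arises because $tb_{0}$, which is about $A^{2}$, has to exceed $DT$, which
is about $rd^{2}$.

We do not claim that the dependence on $c$ in Theorem \ref{thD} is optimal; random graphs rule out only bounds larger than $c^{\Omega_{r}(d)}n$. By (\ref{prune}) and
(\ref{size}), any better lower bound for the number of frames carries over to all degenerate graphs and hypergraphs.

\end{document}
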